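\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\R}{\mathrm R}
\newcommand{\Q}{\mathrm Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\begin{document}

\title[Logarithmic Quantum Communication]{LOGARITHMIC QUANTUM VERSUS NEARLY LINEAR CLASSICAL COMMUNICATION FOR TOTAL FUNCTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Total Boolean functions are constructed which can be computed with two
quantum messages of length $O(\log n)$, while every randomized protocol
needs $\Omega(n^{1-\varepsilon})$ bits; with $O(\log^2 n)$ qubits, the
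classical lower bound is raised to $(1-\varepsilon)\,n$.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

\noindent
Let $f$ be a Boolean function of two arguments,
$$
f:\{0,1\}^n \times \{0,1\}^n \rightarrow \{0,1\},
$$
of which the first is known to Alice and the second to Bob. Denote by
$\R(f)$ the least number of bits that they have to exchange, using public
random coins and any number of rounds, in order to find $f(x,y)$ with error
probability at most $1/3$ on every input. Denote by $\Q(f)$ the corresponding
number of qubits, without prior entanglement. A theorem of I. Kremer [K]
limits the possible gain from quantum communication by
\begin{equation}\label{kremer}
\R(f) \leq 2^{C\,\Q(f)}.
\end{equation}
Here and below $c,C,n_0$ are positive absolute constants, and logarithms are
taken to base 2.

For partial functions, where the input is promised to lie in a given subset,
the exponential growth in \eqref{kremer} cannot be avoided. This goes back to
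R. Raz [Ra]; see B. Klartag and O. Regev [K-R] for protocols with one
quantum message. Moreover, by results of N. Bansal and M. Sinha [B-S] and
A. A. Sherstov, A. A. Storozhenko and P. Wu [S-S-W], for every
$\varepsilon>0$ there are partial functions with
\begin{equation}\label{partial}
\Q(f) = O_\varepsilon(\log n), \qquad
\R(f) = \Omega_\varepsilon(n^{1-\varepsilon}).
\end{equation}
An analog for exact quantum protocols was obtained by Z. Ye [Ye].

For total functions, only polynomial gaps were known until 2026, cf.
[B-C-W], [A]. Then D. Gavinsky [G2] found a total function with a
polylogarithmic quantum protocol of two messages, for which $\R(f)$ is at least
$n^{1/6}$ up to logarithmic factors. F. Le Gall [LG] raised the exponent to
$1/2$ for two messages, and to $1-\varepsilon$ for a number of messages of
order $1/\varepsilon$. In both constructions the quantum protocol solves at
least about $\log n$ instances of a partial function, each at a cost of at
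least about $\log n$ qubits. The resulting separations have the form
$\R(f) \geq 2^{c\,\Q(f)^\alpha}$ with $\alpha \leq 1/2$, and they leave open
whether \eqref{kremer} can be improved in the absence of a promise.

We show that it cannot, and that even \eqref{partial} holds for total
functions. Write $\Q_2(f)$ for the quantum complexity when Alice sends one
message, Bob replies once, and Alice gives the answer.

\begin{theorem}\label{thm1}
For all $n \geq n_0$ and $0<\varepsilon \leq 1/2$, there is a total function
$f$ on $\{0,1\}^n \times \{0,1\}^n$ such that
\begin{equation}\label{main}
\Q_2(f) \leq \frac{C}{\varepsilon}\,\log n, \qquad
\R(f) \geq c\,n^{1-\varepsilon}.
\end{equation}
\end{theorem}

With $\varepsilon = 1/2$, this gives total functions of unbounded complexity
for which $\R(f) \geq 2^{c\,\Q(f)}$. In contrast with [B-S], [S-S-W] and [LG],
the number of messages does not increase as $\varepsilon \rightarrow 0$.

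The functions are explicit and computable in polynomial time. Alice and Bob
hold homogeneous polynomials $x_1,\dots,x_{16}$ and $y_1,\dots,y_{16}$ of
degree $d$ in two variables over a finite field of characteristic $p$.
They have to decide whether
$$
z = x_1y_1 + \dots + x_{16}y_{16}
$$
is invariant under some transvection of the plane. In Theorem \ref{thm1} the
prime $p$ is of order $n^\varepsilon$. Other choices of $p$ lead to a whole
scale of separations.

\begin{theorem}\label{thm2}
For all $n \geq n_0$ and $2 \leq \lambda \leq \sqrt{n}$, there is a total
function $f$ on $\{0,1\}^n \times \{0,1\}^n$ such that
$$
\Q_2(f) \leq C\,\frac{\log^2 n}{\log \lambda}, \qquad
\R(f) \geq c\,\frac{n}{\lambda}.
$$
\end{theorem}

At the other end of this scale the classical complexity is to be compared
with $n$, the cost of sending one of the inputs. If explicitness is given up,
the constant in the lower bound may be brought arbitrarily close to 1.

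\begin{theorem}\label{thm3}
For all $n \geq n_0$ and $n^{-1/3} \leq \varepsilon < 1$, there is a total
function $f$ on $\{0,1\}^n \times \{0,1\}^n$ such that
$$
\Q_2(f) \leq \frac{C}{\varepsilon}\,\log^2 n, \qquad
\R(f) \geq (1-\varepsilon)\,n.
$$
\end{theorem}

For instance, $O(\log^3 n)$ qubits may suffice for a function on which no
randomized protocol saves more than $n/\log n$ bits over the trivial one.
Our results do not decide whether $\Q(f) = O(\log n)$ is compatible with
$\R(f) \geq cn$, nor whether \eqref{main} is possible with a single message.

Let us describe the argument and the origin of its tools. The quantum players
evaluate $z$ in superposition, as in [B-C-W], and test all transvections at
once. Such simultaneous tests are known from the hidden subgroup problem
[E-H-K] and from property testing [H-L-M]; in communication complexity a test
of this kind was used by Gavinsky [G1] for cyclic shifts. Since a transvection
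has order $p$, every evaluation lowers the weight of a wrong candidate by a
factor of about $p$. For $p$ of order $n^\varepsilon$, a bounded number of
evaluations is therefore enough.

On the classical side, we have to bound the complexity of membership in a
union of linear subspaces, a type of problem studied in [C-M-S], [C-G-S] for
the sum of the two inputs. We adapt the decomposition of rectangles due to
G\"o\"os, Lovett, Meka, Watson and Zuckerman [G-L-M-W-Z], with residues modulo
polynomials in place of blocks of coordinates. It shows, roughly speaking,
that on a large rectangle the players know nothing about $z$ beyond its residue
modulo one polynomial of low degree. For most transvections, however, every
such residue is attained by an invariant polynomial.

Section 2 contains the rectangle bound in the form that we need.
The functions are defined in Section 3, and the quantum protocol is given in
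Section 4. Section 5 deals with the distribution of $z$ for independent
inputs. Theorems \ref{thm1}--\ref{thm2} are proved in Section 6, and Theorem
\ref{thm3} in Section 7. Two auxiliary statements, on Hankel forms and on
random sampling, are proved in the Appendix (Sections 8--9).

\section{{\bf Rectangle Bounds on Product Spaces}}

\noindent
Let $\cX$ and $\cY$ be finite non-empty sets. The letter $\mu$ will stand for
the uniform probability measure on either of them or on their product.
A rectangle is a set $A \times B$ with $A \subset \cX$, $B \subset \cY$.

We call a function $w:\cX \times \cY \rightarrow [0,\infty)$
{\it $(\gamma,\delta)$-thick}, if its mean value is at least $\gamma$ on every
rectangle of measure greater than $\delta$. In that case, for all rectangles,
\begin{equation}\label{thick}
\int_{A \times B} w\,d\mu \, \geq \, \gamma\,\big(\mu(A \times B) - \delta\big).
\end{equation}
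The following is a version of the corruption bound of Yao [Ya], cf. also [Rz].

\begin{proposition}\label{corr}
Let $f:\cX \times \cY \rightarrow \{0,1\}$ satisfy $\mu\{f=1\} \leq 0.1$.
Suppose that there is a $(0.7,\delta)$-thick function $w$ which vanishes on
$\{f=0\}$ and has $\int w\,d\mu \leq 1.1$. Then
$$
\R(f) \geq \log \frac{1}{\delta} - 5.
$$
\end{proposition}

\begin{proof}[{\bf Proof}]
Take a protocol of cost $\R(f)$ and let the answer be announced with one more
bit. Once all coins are fixed, the inputs with answer 0 form a disjoint union
of at most $2^{\R(f)+1}$ rectangles. Sum \eqref{thick} over these rectangles
and average over the coins. If $\rho(x,y)$ is the probability of the answer 0,
we get
$$
\int w\rho\,d\mu \, \geq \, 0.7\,\Big(\int \rho\,d\mu - 2^{\R(f)+1}\delta\Big).
$$
The left-hand side is at most $1.1/3$, while
$\int \rho\,d\mu \geq 0.9 \cdot \frac{2}{3} = 0.6$. Hence
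$2^{\R(f)+1}\delta \geq 0.6 - \frac{11}{21} > \frac{1}{16}$.
\end{proof}

\section{{\bf Binary Forms and Transvections}}

\noindent
From now on, $p$ is a prime and $d,k,L$ are positive integers such that
\begin{equation}\label{param}
d \geq 10, \qquad p \leq d, \qquad L \leq d, \qquad q = p^k \geq 50\,d^2.
\end{equation}
In particular, $q \geq 5000$. Theorems \ref{thm1}--\ref{thm2} use only the case
$L=1$.

Let $\F$ be the field with $q$ elements. By a form we mean a homogeneous
polynomial in $u=(u_1,u_2)$ with coefficients in $\F$. The forms of degree $j$,
together with 0, make up a space $S_j$ of dimension $j+1$. For a non-zero form
$h$, put
$$
(h)_j = \{z \in S_j: \ h \ \text{divides} \ z\}.
$$
This subspace has codimension $\min\{\deg h,\,j+1\}$ in $S_j$.

Put $\omega(u,v) = u_1v_2 - u_2v_1$. Every non-zero $v \in \F^2$ defines the
transvection $T_v u = u + \omega(u,v)\,v$. Since $\omega(v,v)=0$, its powers are
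$$
T_v^j u = u + j\,\omega(u,v)\,v,
$$
so $T_v$ has order $p$. Consider the spaces of invariant forms and their union,
$$
W_v = \{z \in S_{2d}: \ z \circ T_v = z\}, \qquad Z = \bigcup_{v \neq 0} W_v.
$$
For $x,y$ in $V = S_d^{16}$, write
$x \cdot y = x_1y_1 + \dots + x_{16}y_{16} \in S_{2d}$. Our function is defined
for all $x = (x^1,\dots,x^L)$ and $y = (y^1,\dots,y^L)$ in $V^L$ by
\begin{equation}\label{def}
F(x,y) =
\begin{cases}
1, & \text{if } x^l \cdot y^l \in Z \text{ for some } l \leq L,\\
0, & \text{otherwise.}
\end{cases}
\end{equation}

To describe $W_v$, put $Y(u) = \omega(u,v)$ and choose a linear form $X$ with
$X(v)=1$. Then $X,Y$ are linearly independent, and
$X \circ T_v = X+Y$, $Y \circ T_v = Y$. The map $z \mapsto z/Y^{2d}$ identifies
$S_{2d}$ with the polynomials of degree at most $2d$ in the variable
\begin{equation}\label{chart}
t = X/Y,
\end{equation}
and $T_v$ acts by $t \mapsto t+1$. If a polynomial $g$ of degree $j \geq 1$ has
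leading coefficient $a$, then $t^{j-1}$ has coefficient $ja$ in
$g(t+1)-g(t)$. Thus the degree of a non-zero invariant polynomial is divisible
by $p$, and consequently
\begin{equation}\label{dim}
\dim W_v \leq \frac{2d}{p} + 1 \leq d+1.
\end{equation}

The next lemma says that a residue of low degree is compatible with invariance
under almost any transvection. Here and later we use the Schwartz--Zippel
bound: a non-zero polynomial of degree $j$ in two variables, with coefficients
in any extension of $\F$, has at most $jq$ zeros in $\F^2$.

\begin{lemma}\label{generic}
Let $H$ be a non-zero form of degree $\Delta \leq d/p$. Then
\begin{equation}\label{span}
W_v + (H)_{2d} = S_{2d}
\end{equation}
for all non-zero $v \in \F^2$, except for a fraction of at most $1/100$.
\end{lemma}

\begin{proof}[{\bf Proof}]
We may assume that $\Delta \geq 1$. Let the non-zero vectors
$\alpha_1,\dots,\alpha_s$, with coordinates in the algebraic closure of $\F$,
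represent the distinct zeros of $H$ on the projective line. Their
multiplicities $m_1,\dots,m_s$ add up to $\Delta$. Call $v$ good, if none of the
quantities
$$
\omega(\alpha_i,v), \qquad
\omega(T_v^j\alpha_i,\alpha_{i'}) =
\omega(\alpha_i,\alpha_{i'}) + j\,\omega(\alpha_i,v)\,\omega(v,\alpha_{i'})
$$
vanishes, where $1 \leq i \leq s$ in the first expression, and $i<i'$,
$1 \leq j \leq p-1$ in the second. These are non-zero polynomials in $v$, and
their product has degree at most
$s + (p-1)s(s-1) \leq p\Delta^2 \leq q/100$. Hence at most $q^2/100$ vectors,
including $v=0$, fail to be good.

Fix a good $v$ and pass to the variable \eqref{chart}. As $Y(\alpha_i) \neq 0$,
the polynomial $\widetilde H = H/Y^\Delta$ has degree exactly $\Delta$, with
roots $t_i = X(\alpha_i)/Y(\alpha_i)$ of multiplicities $m_i$. The remaining
conditions mean that $t_i - t_{i'}$ does not belong to the prime field for
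$i \neq i'$. So the polynomial $\varphi(t) = t^p - t$ takes distinct values at
$t_1,\dots,t_s$.

The polynomials $g \circ \varphi$ with $g \in \F[t]$, $\deg g < \Delta$, are
invariant and have degree at most $2d$. They make up a subspace of $W_v$ of
dimension $\Delta$. Suppose that $\widetilde H$ divides $g \circ \varphi$. Since
$\varphi' = -1$, the polynomial $g$ then vanishes at $\varphi(t_i)$ to order at
least $m_i$ for every $i$, which forces $g=0$. Thus this subspace meets
$(H)_{2d}$ only at zero. As $(H)_{2d}$ has codimension $\Delta$, we obtain
\eqref{span}.
\end{proof}

\section{{\bf Quantum Test for Invariance}}

\noindent
The upper bounds in all three theorems come from one protocol.

\begin{proposition}\label{quantum}
The function \eqref{def} satisfies
$$
\Q_2(F) \leq 296\,Lk\,\lceil \log q \rceil.
$$
\end{proposition}

\begin{proof}[{\bf Proof}]
First let $L=1$ and $z = x \cdot y$. All registers have dimension $q$, with
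basis indexed by $\F$. Alice prepares the state
$$
\frac{1}{q} \sum_{u \in \F^2} |u,\,x_1(u),\dots,x_{16}(u)\rangle
$$
and sends its 18 registers to Bob. Bob appends a register in the state
$|0\rangle$, applies the permutation
$$
|u,\,a_1,\dots,a_{16},\,b\rangle \mapsto
\Big|u,\,a_1,\dots,a_{16},\,b + \sum_i a_i\,y_i(u)\Big\rangle,
$$
and returns all 19 registers. Alice subtracts $x_i(u)$ from the register
containing it, for every $i$, and discards these 16 registers, which are now in
the state $|0\rangle$. She is left with
$$
\psi = \frac{1}{q} \sum_{u \in \F^2} |u,\,z(u)\rangle.
$$
This is done $8k$ times in parallel, so that Alice obtains
$\Psi = \psi^{\otimes 8k}$ at the cost of $37 \cdot 8k\,\lceil \log q \rceil$
qubits.

The unitary operator $U_v|u,b\rangle = |T_vu,b\rangle$ has order $p$. Hence
$$
\Pi_v = \Big(\frac{1}{p} \sum_{j=0}^{p-1} U_v^j\Big)^{\otimes 8k}
$$
is an orthogonal projection. Let $\Pi$ be the spectral projection of
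$\Lambda = \sum_{v \neq 0} \Pi_v$ corresponding to the interval $[1/q,\infty)$.
Alice performs the measurement $\{\Pi,\,I-\Pi\}$ and answers 1 in the case of
the first outcome.

If $z \in W_v$, then $\Pi_v\Psi = \Psi$. Using $\Pi_v \leq \Lambda$, we see that
the probability of error is
$$
\|(I-\Pi)\,\Pi_v\Psi\|^2 \leq \|(I-\Pi)\,\Pi_v\,(I-\Pi)\| \leq
\|(I-\Pi)\,\Lambda\,(I-\Pi)\| \leq \frac{1}{q}.
$$

Now let $z \notin Z$. For $1 \leq j \leq p-1$, the map $T_v$ is a power of
$T_v^j$, because $p$ is prime. Therefore $z \circ T_v^j - z$ is a non-zero form
of degree $2d$, and
$$
\langle \psi,U_v^j\psi \rangle =
\frac{1}{q^2}\,\big|\{u \in \F^2: z(T_v^ju) = z(u)\}\big|
\leq \frac{2d}{q} \leq \frac{1}{25\,p}.
$$
It follows that
$\langle \Psi,\Pi_v\Psi \rangle \leq (1.04/p)^{8k} \leq p^{-4k} = q^{-4}$ for
every $v \neq 0$. Since $\Pi \leq q\Lambda$, the probability of error is
$$
\langle \Psi,\Pi\Psi \rangle \leq q\,\langle \Psi,\Lambda\Psi \rangle
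\leq q \cdot q^2 \cdot q^{-4} = \frac{1}{q}.
$$

In the general case the $L$ tests are run in parallel, and the answer is 1 if
one of them gives 1. The probability of error is at most $L/q < 1/3$.
\end{proof}

\section{{\bf Character Sums for Spread Distributions}}

\noindent
We call a random element $x$ of $V$ {\it spread with modulus $h$}, where $h$ is
a non-zero form, if it takes values in one coset $K$ of the subspace
$(h)_d^{16}$, and if
\begin{equation}\label{spread}
\Prob\{x \in K'\} \, \leq \, q^{\deg g}\,\frac{|K'|}{|K|}
\end{equation}
for every non-zero form $g$ and every coset $K' \subset K$ of $(hg)_d^{16}$.
Thus $x$ is fixed modulo $h$, while no finer residue is too likely. This is an
analog of the blockwise density of [G-L-M-W-Z]. For example, a uniformly
distributed element of $V$ is spread with modulus 1.

To estimate the Fourier coefficients of the law of $x \cdot y$, we need a
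classical fact about Hankel matrices, which goes back to Sylvester (cf.
[I-K]). Given a non-zero linear functional $\eta$ on $S_m$, let $r(\eta)$ be
the least degree of a non-zero form $g$ such that $\eta$ vanishes on $(g)_m$.

\begin{lemma}\label{hankel}
Let $m = a+b$ with integers $a,b \geq 1$, and let $\eta \neq 0$ be a linear
functional on $S_m$. Then $1 \leq r(\eta) \leq \frac{m}{2}+1$, and the bilinear
form $(\phi,\phi') \mapsto \eta(\phi\phi')$ on $S_a \times S_b$ has rank at least
$\min\{r(\eta),\,a+1,\,b+1\}$.
\end{lemma}

A proof is included in Section 8. Up to a scalar factor there are at most
$2q^r$ non-zero forms $g$ of degree $r$, and at most $q^r$ functionals vanish on
a given $(g)_m$. Hence
\begin{equation}\label{count}
\big|\{\eta: r(\eta) = r\}\big| \leq 2q^{2r}.
\end{equation}

\begin{proposition}\label{equi}
Let $x$ and $y$ be independent random elements of $V$, spread with moduli $h$
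and $h'$ of degrees at most $d/2$. If a linear subspace $W$ of $S_{2d}$
satisfies $W + (hh')_{2d} = S_{2d}$, then
$$
\bigg|\,\frac{|S_{2d}|}{|W|}\,\Prob\{x \cdot y \in W\} - 1\bigg|
\, \leq \, \frac{4}{q}.
$$
\end{proposition}

\begin{proof}[{\bf Proof}]
Fix a non-trivial additive character $\chi$ of $\F$, and let $W^\perp$ be the
space of linear functionals on $S_{2d}$ vanishing on $W$. By the orthogonality
of characters,
\begin{equation}\label{fourier}
\frac{|S_{2d}|}{|W|}\,\Prob\{x \cdot y \in W\} =
\sum_{\xi \in W^\perp} \E\,\chi\big(\xi(x \cdot y)\big),
\end{equation}
and the term with $\xi=0$ equals 1. Put $a = d - \deg h$, $b = d - \deg h'$ and
$m = a+b$. With each $\xi \in W^\perp$ we associate the functional
$\eta(\phi) = \xi(hh'\phi)$ on $S_m$. By the assumption on $W$, the linear map
$\xi \mapsto \eta$ is injective. We claim that, for $\xi \neq 0$,
\begin{equation}\label{coef}
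\big|\E\,\chi\big(\xi(x \cdot y)\big)\big| \leq q^{-3r}, \qquad r = r(\eta).
\end{equation}

Write $x = x_* + h\bar x$ and $y = y_* + h'\bar y$, where $x_*,y_*$ are
non-random, $\bar x \in S_a^{16}$ and $\bar y \in S_b^{16}$. Expanding the
product, we get
$$
\chi\big(\xi(x \cdot y)\big) =
\theta(\bar x)\,\theta'(\bar y)\,\chi\big(\eta(\bar x \cdot \bar y)\big)
$$
with functions $\theta,\theta'$ of absolute value 1. Let $\varrho$ be the rank of
the bilinear form in Lemma \ref{hankel}. Since $r \leq d+1$ and $a,b \geq d/2$,
that lemma gives $\varrho \geq r/2$. The form $\eta(\bar x \cdot \bar y)$ has rank
$16\varrho$. It induces a non-degenerate pairing $\beta$ between the quotients
of $S_a^{16}$ and $S_b^{16}$ by its left and right kernels, and each of these
quotients has $M = q^{16\varrho}$ elements.

Take a non-zero $g$ of degree $r$ such that $\eta$ vanishes on $(g)_m$. The left
kernel contains $(g)_a^{16}$, so every class $\kappa$ of the first quotient is a
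union of cosets of this subspace. By \eqref{spread},
$\Prob\{\bar x \in \kappa\} \leq q^r/M$. Hence the numbers
$\sigma(\kappa) = \E\,\theta(\bar x)\,1_{\{\bar x \in \kappa\}}$ satisfy
$$
\sum_\kappa |\sigma(\kappa)|^2 \leq \sum_\kappa \Prob\{\bar x \in \kappa\}^2
\leq \frac{q^r}{M}.
$$
The same is true for the numbers $\sigma'(\kappa')$ defined by $\bar y$ and
$\theta'$. The matrix with entries $\chi(\beta(\kappa,\kappa'))$ has orthogonal
rows, and therefore operator norm $\sqrt{M}$ (this is Lindsey's lemma, cf.
[C-G]). By independence,
$$
\big|\E\,\chi\big(\xi(x \cdot y)\big)\big| =
\Big|\sum_{\kappa,\kappa'}
\sigma(\kappa)\,\sigma'(\kappa')\,\chi(\beta(\kappa,\kappa'))\Big|
\leq \frac{q^r}{\sqrt{M}} = q^{r - 8\varrho},
$$
which proves \eqref{coef}.

In view of \eqref{count}, the non-zero $\xi$ contribute to \eqref{fourier} at
most $\sum_{r \geq 1} 2q^{-r} \leq 4/q$ in absolute value.
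\end{proof}

\section{{\bf Decomposition of Rectangles. Proof of Theorems 1.1--1.2}}

\noindent
In order to apply Proposition \ref{equi} to arbitrary rectangles, we cut their
sides into pieces, following the scheme of [G-L-M-W-Z]. Put
$$
D = \frac{Ld}{100\,p}.
$$
A non-empty set $A \subset V^L$ will be called {\it regular}, if the components
$x^1,\dots,x^L$ of a uniformly distributed element of $A$ are spread with some
moduli $h_1,\dots,h_L$ of total degree at most $D$.

\begin{lemma}\label{decomp}
Every set $A \subset V^L$ is a disjoint union of regular sets and of a remainder
of measure at most $q^{-D}$.
\end{lemma}

\begin{proof}[{\bf Proof}]
It suffices to find a regular subset of $A$ when $\mu(A) > q^{-D}$, since it may
then be removed and the step repeated. Consider the quantity
$$
q^{-(\deg h_1 + \dots + \deg h_L)}\ \frac{|A \cap K|}{|K|},
$$
where the $h_l$ are non-zero forms, $K = K_1 \times \dots \times K_L$, and $K_l$
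is a coset of $(h_l)_d^{16}$. It exceeds $q^{-D}$ for $h_1 = \dots = h_L = 1$, and
is less than $q^{-D}$ when the total degree exceeds $D$. So it attains its
maximum at some choice of total degree at most $D$, with
$A \cap K \neq \emptyset$.

In this choice, replace one $h_l$ by $h_lg$, and $K_l$ by a coset
$K_l' \subset K_l$ of $(h_lg)_d^{16}$. For the new product $K'$, maximality gives
$$
\frac{|A \cap K'|}{|A \cap K|} \leq q^{\deg g}\,\frac{|K_l'|}{|K_l|}.
$$
This is \eqref{spread} for the $l$-th component. Thus $A \cap K$ is regular.
\end{proof}

Now introduce on $V^L \times V^L$ the weight
\begin{equation}\label{weight}
w(x,y) = \frac{1}{L\,(q^2-1)} \sum_{l=1}^L \sum_{v \neq 0}
\frac{|S_{2d}|}{|W_v|}\ 1_{\{x^l \cdot\, y^l \in W_v\}}.
\end{equation}
It vanishes on $\{F=0\}$ and is bounded by $q^{2d+1}$.

\begin{proposition}\label{lower}
The weight $w$ is $(0.9,\,32\,q^{-D})$-thick, and
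\begin{equation}\label{mass}
\int w\,d\mu \leq 1.001, \qquad \mu\{F=1\} \leq 0.001.
\end{equation}
As a consequence,
\begin{equation}\label{RF}
\R(F) \, \geq \, \frac{Ld\,\log q}{100\,p} - 10.
\end{equation}
\end{proposition}

\begin{proof}[{\bf Proof}]
Proposition \ref{equi} with $h = h' = 1$ applies to uniformly distributed inputs
and to every $W_v$. It gives $\int w\,d\mu \leq 1 + 4/q$ and, together with
\eqref{dim},
$$
\mu\{F=1\} \leq L q^2 \cdot 2q^{-d} \leq q^{3-d}.
$$
This proves \eqref{mass}.

Next, let $A$ and $B$ be regular, with moduli $h_l$ and $h_l'$. Under the uniform
distribution on $A \times B$, the elements $x^l$ and $y^l$ are independent. Since
$\sum_l \deg(h_lh_l') \leq 2D$, the inequality $\deg(h_lh_l') > d/p$ holds for at
most $2Dp/d = L/50$ indices $l$. For any other index both moduli have degree at
most $d/2$. By Lemma \ref{generic} with $H = h_lh_l'$, Proposition \ref{equi} then
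applies to $W_v$ for a fraction at least $0.99$ of the vectors $v \neq 0$.
All terms in \eqref{weight} being non-negative, the mean value of $w$ on
$A \times B$ is at least
$$
0.98 \cdot 0.99 \cdot (1 - 4/q) \geq 0.96.
$$

For an arbitrary rectangle, we decompose both sides by Lemma \ref{decomp} and
omit the remainders. This yields
$$
\int_{A \times B} w\,d\mu \geq 0.96\,\big(\mu(A \times B) - 2q^{-D}\big),
$$
which is at least $0.9\,\mu(A \times B)$ when $\mu(A \times B) > 32\,q^{-D}$.
Finally, \eqref{RF} follows from Proposition \ref{corr}.
\end{proof}

\begin{remark}
The dependence on $p$ in \eqref{RF} is the right one for these functions.
Let $L=1$. Using public coins, choose $m = \lceil 4d/p \rceil + 8$ independent
uniform points of $\F^2$. Alice sends the values of $x$ at these points, and Bob
checks whether $z = x \cdot y$ agrees there with some element of $Z$. If
$z \notin Z$, then by \eqref{dim} this happens with probability at most
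$|Z|\,(2d/q)^m \leq q^{2d/p+3}\,q^{-m/2} \leq 1/q$. Treating the components
separately, we get $\R(F) \leq CLd\,(\log q)/p$ for any $L$ as in \eqref{param}.
\end{remark}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}}]
Take $L=1$ and, by Bertrand's postulate, a prime $p$ with
$\lambda/2 < p \leq \lambda$. Note that $p \geq \sqrt{\lambda}$. Let $q = p^k$ be
the least power of $p$ with $q \geq n^2$, so that $q \leq n^3$, and let $d$ be the
largest integer with
$$
16\,(d+1)\log q \leq n.
$$
Then $d \leq n/16$, and $d \log q \geq n/20$ for large $n$. In particular,
$d \geq \sqrt{n}$, and the conditions \eqref{param} are met.

Since $|V| \leq 2^n$, there is a map of $\{0,1\}^n$ onto $V$. Composing $F$ with
it in both arguments, we obtain a total function $f$ with the same
communication complexities as $F$. By Proposition \ref{quantum} and \eqref{RF},
$$
\Q_2(f) \leq 296\,\frac{\log q}{\log p}\,\lceil \log q \rceil
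\leq C\,\frac{\log^2 n}{\log \lambda}, \qquad
\R(f) \geq \frac{n}{2000\,\lambda} - 10.
$$
As $n/\lambda \geq \sqrt{n}$, the last expression is at least $cn/\lambda$ for
$n \geq n_0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm1}}]
Apply Theorem \ref{thm2} with $\lambda = \max\{2,n^\varepsilon\}$.
\end{proof}

\section{{\bf Random Submatrices. Proof of Theorem 1.3}}

\noindent
The lower bound \eqref{RF} grows linearly with $L$, whereas the bound
$q^{2d+1}$ on the weight does not depend on $L$. This makes it possible to
shorten the inputs almost to the length of the lower bound, by keeping a random
set of rows and columns of the matrix of $F$. We use the following statement,
which is proved in Section 9.

\begin{lemma}\label{sample}
Let $w:\cX \times \cY \rightarrow [0,J]$ be $(\gamma,\delta)$-thick, where
$0.1 < \gamma \leq 1$, and let $|\cX|,|\cY| \leq 2^N$ with $J,N \geq 1$. If
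$x_1,\dots,x_M$ are independent uniform elements of $\cX$, then with probability
at least $0.98$ the function $(i,y) \mapsto w(x_i,y)$ on
$\{1,\dots,M\} \times \cY$ is $(\gamma - 0.1,\,\delta')$-thick, where
$$
\delta' = 34\,\delta + C\,\frac{J^2N^2}{M}.
$$
\end{lemma}

\begin{proof}[{\bf Proof of Theorem \ref{thm3}}]
Let $p=2$, let $q$ be the least power of 2 with $q \geq n^3$, and put
$$
L = \Big\lceil \frac{1000}{\varepsilon} \Big\rceil, \qquad
d = \Big\lceil \frac{200\,n}{L \log q} \Big\rceil.
$$
Since $L \leq 1001\,n^{1/3}$, the conditions \eqref{param} hold for large $n$.
By the choice of $d$, we have $q^{-D} \leq 2^{-n}$. The numbers
$N = \log |V^L| = 16L(d+1)\log q$ and $J = q^{2d+1}$ satisfy
$$
n \leq N \leq Cn, \qquad
2\log J \leq \frac{800\,n}{L} + 6\log q \leq 0.8\,\varepsilon n + 6\log q.
$$

Put $M = 2^n$, choose $x_1,\dots,x_M,\,y_1,\dots,y_M$ independently and uniformly
from $V^L$, and define
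$$
f(i,j) = F(x_i,y_j), \qquad \widetilde w(i,j) = w(x_i,y_j) \qquad
(1 \leq i,j \leq M).
$$
Starting from Proposition \ref{lower}, apply Lemma \ref{sample} to the rows and
then, with the rows fixed, to the columns. With probability at least $0.96$ the
weight $\widetilde w$ is $(0.7,\delta)$-thick with $\delta = CJ^2N^2\,2^{-n}$. By
\eqref{mass} and Markov's inequality,
$$
\Prob\Big\{\int \widetilde w\,d\mu > 1.1\Big\} \leq 0.91, \qquad
\Prob\big\{\mu\{f=1\} > 0.1\big\} \leq 0.01.
$$
Since $0.04 + 0.91 + 0.01 < 1$, some choice of the rows and columns satisfies all
assumptions of Proposition \ref{corr}. For this choice $f$ is a total function of
two $n$-bit arguments, and
$$
\R(f) \geq n - 2\log J - 2\log N - C \geq n - 0.8\,\varepsilon n - C\log n.
$$
This is at least $(1-\varepsilon)\,n$ for $n \geq n_0$, because
$\varepsilon n \geq n^{2/3}$. On the other hand, every protocol for $F$ also
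computes $f$, so $\Q_2(f) \leq CL\log^2 n$ by Proposition \ref{quantum}.
\end{proof}

\section{{\bf Appendix A. Ranks of Hankel Forms}}

\noindent
The argument for Lemma \ref{hankel} is elementary and works in any
characteristic. For $0 \leq j \leq m$, denote by $I_j$ the space of all
$\phi \in S_j$ such that $\eta(\phi\phi')=0$ for all $\phi' \in S_{m-j}$. Thus
$I_a$ and $I_b$ are the left and right kernels of the bilinear form in question.

\begin{proof}[{\bf Proof of Lemma \ref{hankel}}]
We have $I_0 = \{0\}$, since $\eta \neq 0$, and $I_j \neq \{0\}$ for $j > m/2$, by
comparison of dimensions. Hence $r = r(\eta)$, which is the least $j$ with
$I_j \neq \{0\}$, lies between 1 and $\frac{m}{2}+1$. If $r > b$, then
$I_b = \{0\}$, and the rank equals $b+1$.

Let $r \leq b$, and take a non-zero $g \in I_r$. Clearly, $(g)_a \subset I_a$. It is
enough to show that these spaces coincide, since the rank is then
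$\min\{r,\,a+1\}$. Suppose that some $\phi \in I_a$ is not divisible by $g$. Write
$g = g_0g_1$ and $\phi = g_0\phi_1$ with coprime forms $g_1,\phi_1$, so that
$\deg g_0 < r$. The number $j = m - \deg g_0$ satisfies
$j \geq \deg g_1 + \deg \phi_1$, because $b \geq r$. As
$(g_1)_j \cap (\phi_1)_j = (g_1\phi_1)_j$ has codimension
$\deg g_1 + \deg \phi_1$ in $S_j$, we obtain
$$
(g_1)_j + (\phi_1)_j = S_j.
$$
Multiplication by $g_0$ gives $(g_0)_m = (g)_m + (\phi)_m$. Therefore $\eta$
vanishes on $(g_0)_m$, which contradicts the minimality of $r$.
\end{proof}

\section{{\bf Appendix B. Sampling of Rows}}

\noindent
There are too many sets of columns for a direct union bound in Lemma
\ref{sample}. We replace each of them by a short list of its elements, a device
familiar from the sampling of dense graphs and matrices, cf. [G-G-R],
[A-V-K-K].

\begin{proof}[{\bf Proof of Lemma \ref{sample}}]
For a non-empty $B \subset \cY$, let $w_B(x)$ be the mean value of $w(x,\cdot)$ on
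$B$. Put $s = \lceil 2500\,J^2N \rceil$, and for
$\tau = (y_1,\dots,y_s) \in \cY^s$ define
$$
w_\tau(x) = \frac{1}{s} \sum_{j=1}^s w(x,y_j), \qquad
E_\tau = \{x \in \cX: w_\tau(x) < \gamma - 0.02\}.
$$
If the $y_j$ are drawn independently and uniformly from $B$, then by Hoeffding's
inequality, $|w_\tau(x) - w_B(x)| > 0.02$ has probability at most $2e^{-2N}$ for
each $x$. Since $2^{N+1}e^{-2N} < 1$, for every $B$ there is a $\tau$ such that
\begin{equation}\label{approx}
|w_\tau(x) - w_B(x)| \leq 0.02 \quad \text{for all } x \in \cX.
\end{equation}

Let $\nu_\tau$ be the number of $i \leq M$ with $x_i \in E_\tau$. Then
$\E\,e^{\nu_\tau} \leq e^{2M\mu(E_\tau)}$. By Markov's inequality and a union bound
over at most $2^{Ns}$ lists, with probability at least $1 - e^{-4} > 0.98$,
\begin{equation}\label{nu}
\nu_\tau \leq 2M\mu(E_\tau) + Ns + 4 \quad \text{for all } \tau \in \cY^s.
\end{equation}

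Assume that \eqref{nu} holds. Let $A \times B \subset \{1,\dots,M\} \times \cY$ be a
non-empty rectangle on which $w(x_i,y)$ has mean value less than $\gamma - 0.1$,
and choose $\tau$ as in \eqref{approx}. On $E_\tau$ we have $w_B < \gamma$, so the
thickness of $w$ gives
$$
\mu(E_\tau)\,\mu(B) \leq \delta.
$$
Outside $E_\tau$ we have $w_B \geq \gamma - 0.04$. Hence the proportion $\vartheta$
of those $i \in A$ for which $x_i \in E_\tau$ satisfies
$(1-\vartheta)(\gamma - 0.04) < \gamma - 0.1$. This implies $\vartheta > 0.06$ and
$|A| \leq 17\,\nu_\tau$. By \eqref{nu},
$$
\frac{|A|}{M}\,\mu(B) \, \leq \, 34\,\delta + \frac{17\,(Ns+4)}{M}
\, \leq \, \delta',
$$
as required.
\end{proof}

\end{document}
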